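\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\df}{def}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\err}{\mathrm{err}}

\title{Thin Spanning Trees in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spanning tree is $\alpha$-thin if it contains at most an $\alpha$ fraction of the edges of every cut. In a $k$-edge-connected graph, the sampling that underlies fast cut sparsification finds an $O(\log(n)/k)$-thin tree in linear time. We give a randomized algorithm that finds an $O(1/k)$-thin tree, which is optimal, in time $O(m+n\log^{O(1)}(n))$. It also handles arbitrary edge weights and edge costs. The existence of such trees was the strong thin tree conjecture. It was recently proved by OpenAI (2026), together with a polynomial-time construction based on the ellipsoid method. We keep the outline of that proof and replace each of its ingredients by a fast one. In particular, we show that the shortcuts that make effective resistances small can be taken to be stars routed along Steiner forests, and that polylogarithmically many rounds of greedy tree packing suffice to select the edges that they serve.
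\end{abstract}

\section{Introduction}
Cut sparsification replaces a graph by a sparse reweighted subgraph with nearly the same cut values. The classical fast constructions are sampling algorithms, developed by Karger~\cite{Kar99}, Bencz\'ur and Karger~\cite{BK15}, Fung et al.~\cite{FHHP19}, and Forster and de Vos~\cite{FdV21}. They estimate the connectivity of each edge, often by means of a forest packing, and sample the edge at a rate of about $\log(n)$ divided by this estimate. The factor $\log(n)$ pays for a union bound over the cuts, and independent sampling needs it even to keep the graph connected.

This paper removes that factor, in near-linear time, in the extreme case where all selected edges get the same weight and only $n-1$ of them remain. A spanning tree $T$ of a graph $G$ is \emph{$\alpha$-thin} if it contains at most an $\alpha$ fraction of the edges of every cut of $G$. If the minimum cut has $k$ edges, then necessarily $\alpha\ge 1/k$. Goddyn~\cite{God04} conjectured that $\alpha$ can be made to tend to zero as $k$ grows, and the \emph{strong thin tree conjecture} asserts that $\alpha=O(1/k)$ is achievable.

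The known results for general graphs fall into three groups. The first consists of randomized rounding algorithms. Any spanning tree of a sample at rate $\Theta(\log(n)/k)$ is $O(\log(n)/k)$-thin. Asadpour et al.~\cite{AGM17} save a factor $\log\log(n)$ by dependent rounding, and such rounding can be carried out in near-linear time~\cite{CQT21}.

The second group consists of existence proofs. Anari and Oveis Gharan~\cite{AO15} obtain thinness $\poly(\log\log(n))/k$ by reducing effective resistances and applying an extension of the Kadison--Singer theorem of Marcus, Spielman, and Srivastava~\cite{MSS15}. Building on their geometric analysis, OpenAI~\cite{Ope26a} proved the strong conjecture in September 2026.

The third group has one member, the deterministic polynomial-time construction of $O(1/k)$-thin trees in~\cite{Ope26b}. It solves a sequence of semidefinite programs with the ellipsoid method and then applies the polynomial-time Kadison--Singer algorithm of Ezeunala and Jiang~\cite{EJ26}.

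We obtain the thinness of the third group at almost the speed of the first; see Figure~\ref{fig:table}. We write $\partial S$ for the set of edges with exactly one endpoint in $S$.

\begin{theorem}\label{thm:main}
There exists an algorithm that, given a graph $G=(V,E)$ with positive weights $w$, nonnegative edge costs, and a lower bound $\lambda>0$ on its minimum cut, with high probability computes a spanning tree $T$ with
\[
|T\cap\partial S|\le \frac{C}{\lambda}\, w(\partial S)\quad\text{for all }S\subseteq V,\qquad \cost(T)\le \frac{C}{\lambda}\sum_{e\in E}w(e)\cost(e),
\]
where $C$ is an absolute constant. The running time is $O(m+n\log^{O(1)}(n))$.
\end{theorem}

For unit weights and $\lambda=k$ this is an $O(1/k)$-thin tree. If $\lambda$ is not given, it can first be computed in near-linear time~\cite{Kar00}. The pair of guarantees in Theorem~\ref{thm:main} is the one used in~\cite{AGM17} to round the Held--Karp relaxation of the asymmetric traveling salesman problem. Our algorithm also yields an entire packing of thin trees.

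\begin{corollary}\label{cor:packing}
There exists an algorithm that, given $k$ and a $k$-edge-connected multigraph with $m\le n^{O(1)}$ edges, with high probability computes $\Omega(k)$ edge-disjoint spanning trees that are all $O(1/k)$-thin. The running time is $O(m\log^{O(1)}(n))$.
\end{corollary}

\begin{figure}
\centering
\begin{tabular}{|l|ll|}
\hline
Result & Thinness & Running time\\ \hline
\cite{Kar99} & $O(\log(n)/k)$ & $O(m)$\\
\cite{AGM17} & $O(\log(n)/(k\log\log(n)))$ & polynomial; near-linear with \cite{CQT21}\\
\cite{AO15} & $\poly(\log\log(n))/k$ & existence only\\
\cite{Ope26a} & $O(1/k)$ & existence only\\
\cite{Ope26b} & $O(1/k)$ & polynomial, deterministic\\
This paper & $O(1/k)$ & $O(m+n\log^{O(1)}(n))$\\ \hline
\end{tabular}
\caption{Thin trees in general $k$-edge-connected graphs.}
\label{fig:table}
\end{figure}

Our algorithms are Monte Carlo, and we have not tried to optimize the constant $C$ or the large exponent of the logarithm. The proofs use no result of \cite{AO15,MSS15,Ope26a,Ope26b}, so they also give a short proof of the strong thin tree theorem.

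After the overview below, Section~\ref{sc:prelim} collects the known tools. Sections~\ref{sc:shortcuts} and~\ref{sc:prune} construct a large packing on edges of small resistance, and Section~\ref{sc:sign} presents a signing algorithm. Section~\ref{sc:sparse} combines these for sparse unweighted graphs, and Section~\ref{sc:weighted} reduces the general case to that one.

\subsection*{Technical Overview}
Sampling reduces the problem to a graph $H$ with $O(n\log(n))$ edges that packs $k=\Theta(\log(n))$ spanning trees. We then follow the outline of~\cite{Ope26a}. We repeatedly halve the graph so that both the packing and all cuts shrink by a factor $\frac12\pm O(k^{-1/20})$. These errors are summable as $k$ decreases to a constant. Iterated halving of this kind was used earlier by Harvey and Olver~\cite{HO14}. Each halving is a Kadison--Singer signing of two families of vectors, one controlling the cuts and one controlling the packing. For the first family to consist of short vectors, one needs \emph{shortcuts}~\cite{AO15}: extra edges that increase cuts by only a constant factor, but give small effective resistance to most of a packing. Three problems stand between this outline and a fast algorithm.

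The first is to construct shortcuts. As in~\cite{Ope26a}, the basic task is to make the average resistance small on the crossing edges of every partition in a chain. Previous work solves it by semidefinite duality and a ball-packing argument. We simply divide the endpoints of the crossing edges into groups of size $k^{1/5}$ and join each group by a star. The difficulty is to route the stars for up to $\log(n)$ partitions with constant total congestion. We do so by an exchange argument. Crossing edges close many cycles with the trees that span the parts. Hence a constant fraction of the tree length used for one partition is not needed for the coarser ones, and the lengths telescope.

The second problem is circularity: the shortcuts depend on the chain, and the relevant chain depends on which edges have small resistance. This is resolved by a fixed-point theorem in~\cite{Ope26a}, and by convex programs over capacities that depend on the resistances in~\cite{Ope26b}. We also use capacities, but let them perform a random process. In each round, Thorup's ideal loads~\cite{Tho07} identify the partitions that are in danger, and we build shortcuts for them. Every edge then gains a little capacity, each edge that was served badly loses one unit with small probability, and edges that run out are deleted. The randomness keeps the ideal loads stable from one round to the next, even though many edges may be about to disappear. Polylogarithmically many rounds suffice.

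The third problem is the signing. Polynomial-time algorithms were found in 2026~\cite{EJ26,Kat26,JSS26}, but we can afford only polylogarithmically many matrix-vector products. We use a random walk between two matrix barriers in which every coordinate holds a reserve for its future moves. Such reserves appear in these works and, in a form close to ours, in~\cite{Walk26}. Our walk moves a constant fraction of the coordinates at once, along sub-isotropic directions in the spirit of Bansal and Garg~\cite{BG17}. An additional drift keeps the barrier matrices well conditioned, so that they can be inverted by polynomials of low degree.

\section{Notation and Review}\label{sc:prelim}
Graphs are undirected and may have parallel edges. For a function $f$ on edges and an edge set or subgraph $A$ we write $f(A)=\sum_{e\in A}f(e)$. For a graph $H$, possibly weighted, $H(\partial S)$ is the total weight of its edges in $\partial S$. We call a graph \emph{sparse} if it is unweighted and has $O(n\log(n))$ edges. The notation $\tO(\cdot)$ hides factors $\log^{O(1)}(n)$. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$, for any desired constant $c$. The letters $C,C',C_0$ and $k_0$ denote sufficiently large constants. We assume that $n$ exceeds a large constant, since otherwise a minimum-cost spanning tree proves Theorem~\ref{thm:main}.

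\subsection{Tree Packings}
For a partition $\cP$ of a set $U\subseteq V$, its \emph{crossing set} $E(\cP)$ consists of the edges joining different parts. Unless stated otherwise, $U=V$. Given capacities $g\ge0$, the \emph{packing value} of $U$ is
\[
\Phi_g(U)=\min_{\cP}\frac{g(E(\cP))}{|\cP|-1},
\]
where $\cP$ ranges over the partitions of $U$ into at least two parts; for singletons it is $\infty$. For unit capacities on $H$ we write $\Phi(H)=\Phi_g(V)$. This number lies between half the minimum cut and the minimum cut, and does not decrease under contraction. By the theorem of Nash-Williams and Tutte~\cite{NW61,Tut61}, $H$ has a distribution over spanning trees with marginals at most $1/\Phi(H)$. So for any lengths $d\ge0$, some spanning tree has length at most $d(H)/\Phi(H)$. We further define
\[
\sigma_g(uv)=\max_{U\ni u,v}\Phi_g(U),\qquad \df_\kappa(g)=\max_{\cP}\big(\kappa(|\cP|-1)-g(E(\cP))\big)\ge0 ,
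\]
where the second maximum is over all partitions of $V$. The next lemma is standard.

\begin{lemma}\label{lm:partition}
Let $\kappa>0$.
\begin{enumerate}
\item[(a)] The maximal sets $U$ with $\Phi_g(U)\ge\kappa$ form a partition, the \emph{$\kappa$-partition}, and it attains $\df_\kappa(g)$.
\item[(b)] If $\cP$ attains $\df_\kappa(g)$, then $e\in E(\cP)$ when $\sigma_g(e)<\kappa$, and $e\notin E(\cP)$ when $\sigma_g(e)>\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cP$ be a maximizer. Each part has packing value at least $\kappa$, as otherwise refining it would increase the objective. If a set $U$ meets $t\ge2$ parts, merging these parts changes the objective by at least $(\Phi_g(U)-\kappa)(t-1)$. This gives (b), and it gives (a) when $\cP$ is a maximizer with the fewest parts.
\end{proof}

Thorup's \emph{ideal loads} are defined by giving load $1/\Phi(H)$ to the crossing edges of a partition that attains $\Phi(H)$, and recursing on its parts. By the proof above, the ideal load of $e$ is $1/\sigma(e)$, where $\sigma$ refers to unit capacities. In a \emph{greedy tree packing}, each tree is a minimum spanning tree with respect to the number of earlier trees that use each edge.

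\begin{theorem}[Thorup~\cite{Tho07}, see also \cite{dVC24}]\label{thm:thorup}
Let $\epsilon\in(0,1)$. In a connected unweighted multigraph with $m$ edges and minimum cut $\lambda$, consider a greedy packing of at least $6\lambda\log(m)/\epsilon^2$ trees. For every edge $e$, the fraction of trees that contain $e$ differs from $1/\sigma(e)$ by at most $\epsilon/\lambda$.
\end{theorem}

We also use that a graph with minimum cut $\lambda$ has $O(n^{2\alpha})$ cuts of weight at most $\alpha\lambda$~\cite{Kar99}. We refer to a union bound based on this fact as \emph{cut counting}.

\subsection{Effective Resistances}
For $e=uv$, let $b_e=\mathbf 1_u-\mathbf 1_v$. A connected graph $D$ with weights $c$ has Laplacian $L_D=\sum_e c_eb_eb_e^T$, and the \emph{effective resistance} of $e$ is $R_D(e)=b_e^TL_D^+b_e$. Effective resistance is a metric, and it is the minimum energy of a unit flow. Its reciprocal $\min\{x^TL_Dx:x_u-x_v=1\}$ is monotone and concave in the weights. The \emph{leverage} $c_eR_D(e)$ is the probability that $e$ lies in a random spanning tree, drawn with probability proportional to the product of its weights. In particular, the leverages sum to $n-1$.

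\begin{theorem}[\cite{SS11,KS16}]\label{thm:laplacian}
Let $D$ be a connected graph with $m\le n^{O(1)}$ edges and weight ratio $2^{\tO(1)}$. With high probability:
\begin{enumerate}
\item[(a)] The resistances of all edges can be approximated within a factor $1+\epsilon$ in time $\tO(m/\epsilon^2)$.
\item[(b)] In time $\tO(m)$ one can construct a linear map $U_D$ into $\R^n$ with $\frac13b^TL_D^+b\le\|U_Db\|^2\le b^TL_D^+b$ for all $b\perp\mathbf 1$, such that $U_D$ and $U_D^T$ can be applied in time $\tO(m)$.
\end{enumerate}
\end{theorem}
Part (b) is obtained by inverting and scaling the sparse approximate Cholesky factor of~\cite{KS16}.

\subsection{The Computational Model}
We count arithmetic operations, square roots, rounding, comparisons of real numbers, and random draws at unit cost. We make no claim about bit complexity. Every routine is stopped when it exceeds its stated time bound.

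\section{Shortcuts for a Chain of Partitions}\label{sc:shortcuts}
In this section $H$ is an unweighted graph with edge lengths $d\ge0$. A forest in $H$ need not be spanning and may have isolated vertices. We start with the exchange argument. It covers the endpoints of a set $F$ by few subtrees of a tree $Y$, and pays for them by shortening $Y$.

\begin{lemma}\label{lm:exchange}
Let $Y\subseteq H$ be a tree, let $S\subseteq E(Y)$ and $U\subseteq V(Y)$, and let $F$ be a set of edges, each joining two different components of $Y-S$. For every integer $\beta\ge1$, there exist a tree $Y'\subseteq Y\cup F$ containing $U$, and a forest $Z\subseteq Y$ containing all endpoints of $F$, such that $Z$ has $O(\beta(1+|S|+|U|))$ components and
\[
d(Z)\le4\big(d(Y)-d(Y')\big)+8d(F)/\beta .
\]
\end{lemma}
\begin{proof}
Call the $2|F|$ ends of edges in $F$ \emph{ports}, and put $s=|S|+|U|$. If there are fewer than $\beta$ ports, take $Y'=Y$ and let $Z$ consist of isolated vertices. Otherwise, replace vertices by paths of length zero, so that $Y$ has maximum degree three and each vertex carries at most one port. Represent each vertex of $U$ by one of its copies. Contracting these paths at the end increases neither lengths nor numbers of components.

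Partition the vertices of $Y$ into connected \emph{blocks} with between $\beta$ and $3\beta$ ports each. To do so, root $Y$ at a leaf, repeatedly cut off a lowest subtree with at least $\beta$ ports, and join the remainder to an adjacent block. For each block, select a shortest edge of $F$ with a port in it. The selected set $R$ satisfies $d(R)\le2d(F)/\beta$.

\emph{Mark} the vertices of $U$ and the endpoints of $R$ and $S$. Every block contains a mark. Let $Y^*$ be the smallest subtree of $Y$ containing all marks. Its \emph{nodes} are the marks and its vertices of degree three, and they divide it into paths, which we call \emph{chains}. Each edge of $S$ is a chain. Let $\Gamma$ be the graph on the nodes whose edges are the chains and the edges of $R$. We claim that for every set $K$ of chains,
\begin{equation}\label{eq:components}
\Gamma-K\text{ has at most }\tfrac34|K|+2s+1\text{ components.}
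\end{equation}
Removing $K\cup S$ from the tree of chains leaves $N\le|K|+|S|+1$ pieces. A piece without a mark has only nodes of degree three, so at least three removed chains are attached to it. The pieces are arranged in a tree, so fewer than half of them are of this kind. Hence at least $N/2-2s$ pieces contain an endpoint of $R$. Each edge of $R$ joins different components of $Y-S$, and therefore different pieces. After adding $R$, at most $N-\frac12(N/2-2s)=\frac34N+s$ components remain, which proves~\eqref{eq:components}.

Let $Y'$ be a minimum spanning tree of $\Gamma$, where the edges of $R$ are treated as having length zero. Let $\rho$ be the total length of the chains it omits, so that $d(Y')\le d(Y^*)-\rho+d(R)$. Let $K_\theta$ be the set of chains longer than $\theta\ge0$. The number of chains of $K_\theta$ in $Y'$ is the number of components of $\Gamma-K_\theta$ minus one. By~\eqref{eq:components}, at least $\frac14(|K_\theta|-8s)$ of them are omitted. Call the $8s$ longest chains \emph{long}, or all chains if there are fewer, and let $\ell$ be their total length. Integrating over $\theta$ gives $\rho\ge\frac14(d(Y^*)-\ell)$.

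Obtain $Z$ from $Y$ by deleting the edges of the long chains and keeping the components that contain a port. Then
\[
d(Z)\le d(Y)-\ell\le d(Y)-d(Y^*)+4\rho\le4\big(d(Y)-d(Y')+d(R)\big).
\]
At most $8s+1$ components of $Z$ contain a node. Every other component lies in the \emph{region} of a long chain, which consists of the inner vertices of the chain and the subtrees of $Y$ hanging from them. A region has no mark, and only two edges of $Y$ leave it. Every block meeting the region contains one of these two edges. So the region meets at most two blocks and has at most $6\beta$ ports. This bounds the number of components.
\end{proof}

We now apply the exchange along a chain of partitions. The total length obtained does not depend on the length of the chain.

\begin{lemma}\label{lm:forests}
Let $\Phi(H)\ge k\ge4$, and let $A_1\supseteq\dots\supseteq A_J$ be nonempty crossing sets with $|A_{j+1}|\le|A_j|/2$. Then there exist forests $Z_j\subseteq H$ such that $Z_j$ contains all endpoints of $A_j$, has $O(|A_j|/\sqrt k)$ components, and
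\[
\sum_jd(Z_j)=O\big(\log(k)/\sqrt k\big)\cdot d(H).
\]
\end{lemma}
\begin{proof}
Splitting the sequence into $O(\log(k))$ subsequences, we may assume that $|A_{j+1}|\le|A_j|/k$, and we must then prove the bound without the factor $\log(k)$.

Let $\cP_j$ be the $(k/2)$-partition of $H-A_j$. Let $\cP_0$ consist of singletons, let $\cP_{J+1}=\{V\}$, and let $B_j$ be the crossing set of $\cP_j$ in $H$. These partitions are nested, and $A_j\subseteq B_j$. For $1\le j\le J$, Lemma~\ref{lm:partition}(a) gives $|B_j\setminus A_j|\le\frac k2(|\cP_j|-1)$, whereas $|B_j|\ge k(|\cP_j|-1)$. Hence
\begin{equation}\label{eq:sizes}
|B_j|\le2|A_j|,\qquad|\cP_j|\le4|A_j|/k,\qquad|B_{j+1}|\le2|A_j|/k .
\end{equation}
Each part of $\cP_{j+1}$ has packing value at least $k/2$. So for $0\le j\le J$ there is a set $T_j\subseteq B_j\setminus B_{j+1}$ that connects the parts of $\cP_j$ inside each part of $\cP_{j+1}$ in a tree, with $d(T_j)\le\frac2kd(B_j\setminus B_{j+1})$.

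We construct forests $Y_j$ that have one tree in each part of $\cP_j$, containing the endpoints of $B_j$ in that part. We start with $Y_1=T_0$. Given $Y_j$, apply Lemma~\ref{lm:exchange} with $\beta=\lceil\sqrt k\rceil$ inside each part $X\in\cP_{j+1}$. Here $Y$, $S$, and $F$ are the restrictions to $X$ of $Y_j\cup T_j$, $T_j$, and $B_j$, and $U$ is the set of endpoints of $B_{j+1}$ in $X$. Let $Y_{j+1}$ be the union of the trees $Y'$. Let $Z_j$ be the union of the forests $Z$ and the endpoints of $B_{j+1}$. It contains all endpoints of $B_j$, and by~\eqref{eq:sizes} it has $O(\beta(|\cP_j|+|B_{j+1}|))=O(|A_j|/\sqrt k)$ components. Moreover,
\[
d(Z_j)\le4\big(d(Y_j)+d(T_j)-d(Y_{j+1})\big)+8d(B_j\setminus B_{j+1})/\beta .
\]
The sum over $j$ telescopes, and is at most $8d(H)/k+8d(H)/\beta$.
\end{proof}

We call weights $\omega\colon E\to\R_{\ge0}$ \emph{hierarchical} if $\{e:\omega(e)\ge\theta\}$ is a crossing set for every $\theta>0$. Put $b=\lfloor k^{1/5}\rfloor$ and $L=2b^2(1+\log_2(m))$.

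\begin{theorem}\label{thm:oracle}
There exists an algorithm that, given $k\ge k_0$, a sparse graph $H$ with at most $m$ edges and $\Phi(H)\ge k/2$, lengths $d$, and hierarchical weights $\omega$, computes in time $\tO(n)$ a weighted graph $D$ with $O(m)$ edges and loads $\ell\colon E\to[0,L]$ such that:
\begin{enumerate}
\item[(i)] $D(\partial S)\le\ell(\partial S)$ for all $S\subseteq V$;
\item[(ii)] $\sum_ed(e)\ell(e)\le d(H)$;
\item[(iii)] $\sum_e\omega(e)R_{H+D}(e)=O(k^{-1/5})\cdot\omega(H)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $A_1$ be the support of $\omega$. Let $A_{j+1}$ be the largest nonempty level set $\{\omega\ge\theta\}$ of size at most $|A_j|/2$, as long as one exists. Let $q_j=O(|A_j|/\sqrt k)$ be the bound on the number of components from Lemma~\ref{lm:forests}.

Mehlhorn's algorithm~\cite{Meh88} computes in time $O(m+n\log(n))$ a minimum spanning tree of the endpoints of $A_j$ in the shortest-path metric of $d$. Each of its edges is realized by one edge of $H$ and two paths in a common shortest-path forest. Delete the $q_j-1$ longest tree edges, and let $Z_j'$ be a spanning forest of the union of the remaining paths and the endpoints of $A_j$. It has at most $q_j$ components. Walking around the trees of $Z_j$ gives a competing forest in the metric, so $d(Z'_j)\le2d(Z_j)$.

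Walk around each tree of $Z_j'$, list the ends of edges of $A_j$ in the order in which they are met, and cut the list into groups of $b$ consecutive ends, the last possibly smaller. In total there are at most $q_j+2|A_j|/b=O(|A_j|/b)$ groups. The first end of a group is its \emph{center}. We put into $D$ an edge of weight $b$ from the center to each other end of the group. Routing these edges along the walk puts load at most $2b^2$ on each edge of $Z'_j$. So (i) holds for $\ell=2b^2\sum_j\mathbf 1_{Z_j'}$. Since $b^2\log(k)/\sqrt k\to0$, Lemma~\ref{lm:forests} gives (ii).

For (iii), fix $j$ and view $A_j$ as an unweighted graph whose vertices are the groups. Let $\tau_e$ be the resistance of $e$ in this graph, or $0$ if $e$ is a loop. Then $\sum_e\tau_e$ is at most the number of groups. Each edge of this graph corresponds to a path between two centers in $H+D$ of resistance at most $1+2/b\le3$, and these paths are edge-disjoint. Hence $R_{H+D}(e)\le3\tau_e+2/b$, and $\sum_{e\in A_j}R_{H+D}(e)=O(|A_j|/b)$. Every nonempty level set $A$ is contained in some $A_j$ with $|A_j|<2|A|$, so the same bound holds for $A$. Integrating over the levels gives (iii).
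\end{proof}

\section{A Packing on Edges of Small Resistance}\label{sc:prune}
Theorem~\ref{thm:oracle} controls averages only. In this section we delete edges until all remaining ones have small resistance, while keeping almost the whole packing. Throughout, $\eta=1/\lfloor k^{1/10}\rfloor$. Note that a sparse graph has packing value $O(\log(n))$.

\begin{theorem}\label{thm:prune}
There exists an algorithm that, given $k\ge k_0$ and a sparse graph $H$ with $\Phi(H)\ge k$, w.h.p.\ computes in time $\tO(n)$ a subgraph $H'\subseteq H$ and a weighted graph $D\supseteq H$ with $\tO(n)$ edges such that:
\begin{enumerate}
\item[(i)] $\Phi(H')\ge(1-4\eta)k$;
\item[(ii)] $D(\partial S)\le4H(\partial S)$ for all $S\subseteq V$;
\item[(iii)] $R_D(e)=O(\eta)$ for all $e\in H'$.
\end{enumerate}
\end{theorem}

\subsection{The Algorithm}
We set
\[
p=\lceil C\log(n)/\eta\rceil,\quad Q=\lceil Cp\log(n)\rceil,\quad\pi=\frac1{12p},\quad N=\frac{2Q}\pi,\quad\sigma_0=kQ .
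\]
Each edge has a capacity $g(e)$, initially $Q$, and is \emph{live} while $g(e)>0$. Live edges will always satisfy $1\le g(e)\le(1+2\eta)Q$. The importance of an edge is measured by
\[
W_g(e)=\big(\sigma_0/\sigma_g(e)\big)^p .
\]
Let $C_0$ be such that the bound in Theorem~\ref{thm:oracle}(iii) is at most $C_0\eta^2\omega(H)$. The procedure is given in Algorithm~\ref{alg:prune}.

\begin{algorithm}[hbt!]
\caption{\textsc{Prune}$(H,k)$}\label{alg:prune}
Set $g(e)\leftarrow Q$ and $d(e)\leftarrow1$ for all $e\in H$.\\
\For{$t=1,\dots,N$}{
Let $H_t$ be the unweighted graph of live edges.\\
Compute hierarchical weights $\omega$ on $H_t$ that approximate $W_g$ (Lemma~\ref{lm:weights}).\\
Apply Theorem~\ref{thm:oracle} to $(H_t,d,\omega)$, obtaining $D_t$ and $\ell_t$.\\
Estimate $R_{H_t+D_t}(e)$ within a factor $2$. Call $e$ \emph{bad} if the estimate exceeds $288C_0\eta$.\\
Increase $g(e)$ by $\eta\pi$ for every live $e$.\\
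Decrease $g(e)$ by $1$ for every bad $e$, independently with probability $\pi$.\\
Set $g(e)\leftarrow0$ wherever $g(e)<1$.\\
Set $d(e)\leftarrow d(e)(1+\ell_t(e)/L)$ for all $e\in H_t$.
}
\Return{the graph $H'$ of live edges and $D=H+\frac1N\sum_tD_t$.}
\end{algorithm}

\subsection{Correctness}
Call $g$ \emph{safe} if $\Phi_g(V)\ge(1-2\eta)\sigma_0$. The initial capacities are safe. For safe $g$, the unweighted graph of live edges has packing value at least $(1-2\eta)k/(1+2\eta)\ge(1-4\eta)k\ge k/2$. So Theorem~\ref{thm:oracle} applies, and (i) will follow once we show that $g$ stays safe. Put $\nu=(2/3)^p$.

\begin{lemma}\label{lm:weights}
If $g$ is safe, then in time $\tO(n)$ we can compute hierarchical weights $\omega$ on the live edges with $\omega\le2W_g+\nu$ and $W_g\le2\omega+\nu$.
\end{lemma}
\begin{proof}
All capacities are multiples of $\eta\pi$. Replace each edge $e$ by $g(e)/(\eta\pi)$ parallel copies. The resulting multigraph has $\tO(n)$ edges, so its minimum cut is $\tO(1)$. Its minimum cut is also at least $\sigma_0/(2\eta\pi)$. By Theorem~\ref{thm:thorup}, $\tO(1)$ minimum spanning tree computations give numbers $f(e)$ with $|f(e)-1/\sigma_g(e)|\le1/(10p\sigma_0)$.

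Let $f^*(e)\le f(e)$ be the minimum, over live paths between the endpoints of $e$, of the largest $f$-value on the path. Kruskal's algorithm computes these numbers. By Lemma~\ref{lm:partition}(a), every such path has an edge $e'$ with $\sigma_g(e')\le\sigma_g(e)$. Thus $f^*$ obeys the same error bound as $f$. The set $\{f^*\ge\theta\}$ is the crossing set of the components of $\{f<\theta\}$, so $\omega=(\sigma_0f^*)^p$ is hierarchical. If $\sigma_g(e)\le2\sigma_0$, then $\omega(e)$ and $W_g(e)$ agree within a factor $2$. Otherwise both are at most $\nu$.
\end{proof}

The next lemma is the reason for making the decrements random.

\begin{lemma}\label{lm:stable}
Let $g$ be safe, and let $g'$ be the capacities one round later. With high probability, $\frac13W_g(e)\le W_{g'}(e)\le3W_g(e)$ for every edge $e$ that is live under $g$.
\end{lemma}
\begin{proof}
Since live capacities are at least $1$, we have $g'\le(1+1/p)g$, which gives the lower bound. For the upper bound, choose $U$ attaining $\sigma_g(e)$. Every cut of the subgraph induced on $U$ has capacity at least $\Phi_g(U)\ge\Phi_g(V)\ge Q$. A cut of capacity $\kappa$ has at most $\kappa$ live edges. Each of them loses at most $2$, and loses anything only if it is decremented. By Theorem~\ref{thm:chernoff}, the cut loses more than $\kappa/p$ with probability at most $2^{-\kappa/(2p)}$. As $Q/p\ge C\log(n)$, cut counting shows that w.h.p.\ no cut loses this much. The crossing capacity of a partition is half the sum of the cuts of its parts, so $\sigma_{g'}(e)\ge\Phi_{g'}(U)\ge(1-1/p)\sigma_g(e)$.
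\end{proof}

\begin{lemma}\label{lm:safe}
With high probability, $g$ is safe after every round.
\end{lemma}
\begin{proof}
We use the potential
\[
F(g)=\int_0^\infty\df_\kappa(g)\,p\,\sigma_0^p\,\kappa^{-p-1}\,\mathrm d\kappa .
\]
Initially $\df_\kappa(g)=0$ for $\kappa\le\sigma_0$, and always $\df_\kappa(g)\le\kappa n$. So initially $F\le2n\sigma_0$. If $g$ is not safe, then $\df_\kappa(g)\ge\eta\sigma_0$ for all $\kappa\ge(1-\eta)\sigma_0$, and hence $F(g)\ge\eta\sigma_0e^{\eta p}$.

Consider a round that leads from a safe $g$ to $g'$, in which the resistance estimates are correct. Let $\cP'_\kappa$ attain $\df_\kappa(g')$. Then
\[
\df_\kappa(g')-\df_\kappa(g)\le\sum_{e\in E(\cP'_\kappa)}(g(e)-g'(e)).
\]
By Lemma~\ref{lm:partition}(b), apart from the single value $\kappa=\sigma_{g'}(e)$, the edge $e$ occurs in this sum exactly when $\kappa>\sigma_{g'}(e)$. Integrating gives
\[
F(g')-F(g)\le\sum_{e\in H_t}(g(e)-g'(e))\,W_{g'}(e).
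\]
Here $g(e)-g'(e)\le2-\eta\pi$ if $e$ is decremented, and $g(e)-g'(e)=-\eta\pi$ otherwise. On the event $\mathcal E$ of Lemma~\ref{lm:stable}, the right-hand side is therefore at most $6W_g(\text{decremented edges})-\frac13\eta\pi W_g(H_t)$.

A bad edge has resistance more than $144C_0\eta$, so Theorem~\ref{thm:oracle}(iii) gives $\omega(\text{bad})\le\eta\,\omega(H_t)/144$. By Lemma~\ref{lm:weights}, $W_g(\text{bad})\le\eta W_g(H_t)/36+2m\nu$. Since $\mathcal E$ has probability at least $\frac12$,
\[
\E\big[(F(g')-F(g))\mathbf 1_{\mathcal E}\big]\le6\pi W_g(\text{bad})-\tfrac16\eta\pi W_g(H_t)\le12\pi m\nu\le1/N .
\]
Stop the process when $g$ becomes unsafe. Stop it also, and reset the potential to zero, when an estimate or the event $\mathcal E$ fails; w.h.p.\ this never happens. The final potential has expectation at most $2n\sigma_0+1$. As $e^{\eta p}\ge n^{C}$, Markov's inequality finishes the proof.
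\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prune}]
Lemma~\ref{lm:safe} gives (i). For (ii), Theorem~\ref{thm:oracle}(ii) shows that $d(H)$ grows by a factor of at most $1+1/L$ per round. Since $1+x\ge2^x$ on $[0,1]$, every edge satisfies $2^{\sum_t\ell_t(e)/L}\le me^{N/L}$. We have $N=\Omega(\log^3(n))$ and $k=O(\log(n))$, so $N\ge L\log_2(m)$. Hence $\sum_t\ell_t(e)\le3N$, and Theorem~\ref{thm:oracle}(i) gives (ii).

For (iii), suppose that an edge is bad in $3N/4$ rounds. The expected number of its decrements in these rounds is $1.5Q$, and w.h.p.\ there are at least $1.4Q>(1+2\eta)Q$. Such an edge does not survive. So each $e\in H'$ has $R_{H+D_t}(e)=O(\eta)$ for at least a quarter of all $t$. The graph $D$ is the average of the graphs $H+D_t$, and concavity of $1/R$ gives (iii).

Finally, there are $N=\tO(1)$ rounds. Each takes time $\tO(n)$ by Lemma~\ref{lm:weights} and Theorems~\ref{thm:oracle} and~\ref{thm:laplacian}(a), and adds $O(m)$ edges to $D$.
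\end{proof}

\section{A Fast Signing Algorithm}\label{sc:sign}
We need the following matrix-free form of the Kadison--Singer theorem.

\begin{theorem}\label{thm:sign}
For $l=1,2$, let $V_l$ be a matrix with $O(m)$ rows and columns $v_{l,1},\dots,v_{l,m}$, where $V_lV_l^T\preceq I$ and $\|v_{l,i}\|^2\le\delta\le1$. Suppose that $V_l$ and $V_l^T$ can be applied in time $t\ge m$. Then in time $t\cdot\poly(\log(m)/\delta)$ we can compute signs $\chi\in\{\pm1\}^m$ such that, with high probability in $m$,
\[
\Big\|\sum_i\chi_iv_{l,i}v_{l,i}^T\Big\|=O(\sqrt\delta)\qquad\text{for }l=1,2.
\]
\end{theorem}

\subsection{The Algorithm}
We may assume that $m$ is large and that $\delta\ge m^{-2}$, as otherwise any signs will do. Let $P_i$ be the block diagonal matrix with four blocks, the first two equal to $v_{1,i}v_{1,i}^T$ and the last two equal to $v_{2,i}v_{2,i}^T$. Let $J=\diag(I,-I,I,-I)$. Then $\sum_iP_i\preceq I$ and $\tr P_i\le4\delta$, and our goal is $\sum_i\chi_iJP_i\preceq O(\sqrt\delta)I$. All matrices acting on this space below have the same block structure, and so commute with $J$. We set
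\[
c=10^8,\quad u_0=6\sqrt{c\delta},\quad p=\tau=\lceil C\log(m)\rceil,\quad\gamma=\frac{\sqrt\delta}\tau,\quad\Lambda=\frac{3p}\gamma,\quad h=\lceil\Lambda\rceil^{-C'} .
\]
The symbol $\err$ stands for any quantity of absolute value at most $\sqrt h\,\Lambda^{O(1)}$, where the exponent does not depend on $C'$. The integer $C'$ is chosen last, so $\err$ is smaller than any fixed power of $1/\Lambda$ that we need.

The state consists of a fractional signing $x\in\R^m$, \emph{reserves} $r\in\R^m$, a barrier $u\in\R$, and a set $A$ of active indices. It determines
\begin{gather*}
M=uI-\sum_i(x_iJ+r_iI)P_i,\qquad X=M^{-1},\qquad q_i=\tr(P_iX),\qquad a_i=\tr(P_iX^2),\\
\psi_i=2-x_i^2,\qquad z_i=r_i-c\psi_iq_i .
\end{gather*}
The state is \emph{valid} if $M\succeq I/\Lambda$ and $z_i\ge-\gamma$ for all $i\in A$. The second condition ensures that an index whose $q_i$ grows large has enough reserve to be rounded directly.

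A step moves $(x,r)$ in a direction $y=(\xi,\zeta)\in\R^A\times\R^A$. Define
\[
\Xi=\sum_{j\in A}(\xi_jJ+\zeta_jI)P_j,\qquad\varphi_i=\tr(P_iX\Xi X),\qquad(By)_i=\zeta_i+2cx_iq_i\xi_i-c\psi_i\varphi_i\quad(i\in A).
\]
Here $\varphi_i$ and $(By)_i$ are the derivatives of $q_i$ and $z_i$ in the direction $y$. We move almost within the kernel of $B$, using the following lemma, which is proved in Section~\ref{subsc:signtime}.

\begin{algorithm}[hbt!]
\caption{\textsc{Sign}$(V_1,V_2,\delta)$}\label{alg:sign}
Set $x\leftarrow0$, $u\leftarrow u_0$, $A\leftarrow\{1,\dots,m\}$, and $r_i\leftarrow u_0/2$ for all $i$.\\
\For{$\tau/h$ steps}{
Compute $\tilde q_i$ and $\tilde a_i$, and remove from $A$ each $i$ with $|x_i|\ge1$ or $c\tilde q_i\ge2$.\\
If $A=\emptyset$, leave the loop. Otherwise obtain $s$ and $y=(\xi,\zeta)$ from Lemma~\ref{lm:direction}.\\
For $i\in A$, set $x_i\leftarrow x_i+\sqrt h\,\xi_i$ and $r_i\leftarrow r_i+\sqrt h\,\zeta_i-h(7s_i\tilde q_i+\gamma\tilde a_i)$.\\
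Set $u\leftarrow u+h\gamma$.
}
\Return{$\chi_i=1$ if $x_i\ge0$, and $\chi_i=-1$ otherwise.}
\end{algorithm}

\begin{lemma}\label{lm:direction}
Suppose that all states of Algorithm~\ref{alg:sign} so far were valid. In time $t\cdot\poly(\Lambda/h)$ we can w.h.p.\ compute estimates $\tilde q_i,\tilde a_i$ with additive error at most $h$, and numbers $s_i\in(0,1]$ for $i\in A$, and sample a vector $y$. After replacing $y$ by $0$ on an event of probability $m^{-\omega(1)}$, its distribution is symmetric and satisfies:
\begin{enumerate}
\item[(a)] $\E[yy^T]\preceq\diag(s,s)$;
\item[(b)] $s_i\le5000\E[\xi_i^2+\zeta_i^2]+\err$ for all $i\in A$;
\item[(c)] $\sum_{i\in A}s_i\ge|A|/3$;
\item[(d)] $\|y\|_\infty\le\Lambda$ and $\|By\|_\infty\le\err$.
\end{enumerate}
\end{lemma}

\subsection{Correctness}
The initial state is valid: $M\succeq(u_0/2)I$, so $c\psi_iq_i\le16c\delta/u_0\le u_0/2$ and $z_i\ge0$. We analyze the process in which $y$ is modified as in Lemma~\ref{lm:direction}, and which is stopped as soon as the state becomes invalid or a computation in that lemma fails.

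Fix a step, and use primes for the values after it. Active indices satisfy $|x_i|<1$, $1<\psi_i\le2$, and $cq_i\le3$. Let $\Omega=\sum_{j\in A}(7s_j\tilde q_j+\gamma\tilde a_j)P_j$. Then $M'=M-\sqrt h\,\Xi+h(\Omega+\gamma I)$. This perturbation has norm $\err$, so $M'\succ0$ and
\begin{equation}\label{eq:expansion}
X'=X+\sqrt h\,X\Xi X+h\big(X\Xi X\Xi X-X(\Omega+\gamma I)X\big)+h\cdot\err,
\end{equation}
where the error is in operator norm. For block diagonal $Y\succeq0$ and any vector $f$, the expression $f^T\Xi Y\Xi f$ is a positive semidefinite quadratic form in $y$. So property (a) gives
\begin{equation}\label{eq:variance}
\E[\Xi Y\Xi]\preceq2\sum_{j\in A}s_jP_jYP_j .
\end{equation}
Let $K_{ij}=\tr(P_iXP_jX)$ and $\beta_i=\sum_{j\in A}s_jq_jK_{ij}$. As the blocks of $P_j$ have rank at most one, we have $P_jXP_j\preceq q_jP_j$ and $|\tr(JP_iXP_jX)|\le K_{ij}\le q_iq_j$.

\begin{lemma}\label{lm:step}
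For every active $i$,
\begin{gather}
\E[q_i'-q_i]\le-h(5\beta_i+\gamma a_i)+h\cdot\err,\label{eq:q}\\
\E[\varphi_i^2]\le2q_i\beta_i,\label{eq:phi}\\
s_i\le10^6\big(\E[\xi_i^2]+c\beta_i\big)+\err .\label{eq:s}
\end{gather}
\end{lemma}
\begin{proof}
By~\eqref{eq:variance}, $\E\tr(P_iX\Xi X\Xi X)\le2\beta_i$, while $\tr(P_iX\Omega X)\ge7\beta_i-\err$. So \eqref{eq:q} follows from~\eqref{eq:expansion}. Property (a) gives $\E[\varphi_i^2]\le2\sum_js_jK_{ij}^2\le2q_i\beta_i$. By (d), $\zeta_i=-2cx_iq_i\xi_i+c\psi_i\varphi_i+\err$. Using $cq_i\le3$ and \eqref{eq:phi}, we get $\E[\zeta_i^2]\le108\E[\xi_i^2]+72c\beta_i+\err$. Together with (b), this gives~\eqref{eq:s}.
\end{proof}

We now treat the two conditions for validity in turn, and then show that the walk ends.

\begin{lemma}\label{lm:reserve}
With high probability, $z_i\ge-\gamma$ throughout the time that $i$ is active.
\end{lemma}
\begin{proof}
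We have $\psi'_i-\psi_i=-2\sqrt h\,x_i\xi_i-h\xi_i^2$ and $q_i'-q_i=\sqrt h\,\varphi_i+h\Lambda^{O(1)}$. Expanding the product $\psi'_iq'_i$ and using~\eqref{eq:q}, we obtain
\[
\frac1h\E[z_i'-z_i]\ge-7s_iq_i-\gamma a_i+cq_i\E[\xi_i^2]+c(5\beta_i+\gamma a_i)-2c\,\big|\E[\xi_i\varphi_i]\big|-\err .
\]
By Cauchy--Schwarz and~\eqref{eq:phi}, $2|\E[\xi_i\varphi_i]|\le\frac12q_i\E[\xi_i^2]+4\beta_i$. By~\eqref{eq:s} and $cq_i\le3$,
\[
7s_iq_i\le7\cdot10^6q_i\E[\xi_i^2]+21\cdot10^6\beta_i+\err .
\]
Since $c=10^8$, it follows that $\E[z'_i-z_i]\ge-h\cdot\err$. Moreover, $|z_i'-z_i|\le\sqrt h\,|(By)_i|+h\Lambda^{O(1)}\le\sqrt h\cdot\err$. By Azuma's inequality, over $\tau/h$ steps $z_i$ w.h.p.\ never falls more than $\err\le\gamma$ below its initial value.
\end{proof}

The drift $\gamma a_i$ in the reserves was paid for above by the motion of the barrier. Its purpose is the next lemma.

\begin{lemma}\label{lm:condition}
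With high probability, $\|X\|\le\Lambda$ throughout.
\end{lemma}
\begin{proof}
Expanding $\tr(M^{-p})$ to second order gives
\[
\E[\tr X'^p-\tr X^p]\le\frac{hp}2\sum_{l=1}^{p+1}\E\tr(X^l\Xi X^{p+2-l}\Xi)-hp\tr\big(X^{p+1}(\Omega+\gamma I)\big)+h\cdot\err\cdot\tr X^p .
\]
By~\eqref{eq:variance}, the $l$-th expectation is at most $2\sum_js_j\tr(X^lP_jX^{p+2-l}P_j)$. In each block, this trace has the form $(v^TX^lv)(v^TX^{p+2-l}v)$. For $l\in\{1,p+1\}$ the trace is thus at most $q_j\tr(P_jX^{p+1})$. For $2\le l\le p$ it is at most $a_j\tr(P_jX^p)$, because $l\mapsto v^TX^lv$ is log-convex. The term $\gamma I$ absorbs the estimation errors, so $\Omega+\gamma I\succeq\sum_{j\in A}(7s_jq_j+\gamma a_j)P_j$. Hence
\[
\E[\tr X'^p-\tr X^p]\le hp\sum_{j\in A}a_j\tr\big(P_j(pX^p-\gamma X^{p+1})\big)+h\cdot\err\cdot\tr X^p .
\]
Now $pX^p-\gamma X^{p+1}\preceq p(p/\gamma)^pI$, and initially $\|X\|\le p/\gamma$. Summing over the steps shows that $\E\tr X^p\le m^{O(1)}(p/\gamma)^p$ when the process stops. By Markov's inequality, it stops with $\|X\|>3p/\gamma$ with probability at most $m^{O(1)}3^{-p}$.
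\end{proof}

\begin{lemma}\label{lm:progress}
With high probability, $A$ becomes empty.
\end{lemma}
\begin{proof}
Let $\Psi=\sum_{i\in A}(\psi_i+cq_i)$, evaluated after the removals of a step, and let $\Psi=0$ once the process has stopped. Then $|A|\le\Psi\le5|A|$ while it runs, and removals only discard positive terms. By~\eqref{eq:q}, \eqref{eq:s}, and (c),
\[
\E[\Psi'-\Psi]\le-h\sum_{i\in A}\big(\E[\xi_i^2]+5c\beta_i-\err\big)\le-h|A|\big(\tfrac13\cdot10^{-6}-\err\big)\le-10^{-8}h\Psi .
\]
So in the last step, $\E[\Psi]\le6m\exp(-10^{-8}\tau)$. By Lemmas~\ref{lm:reserve} and~\ref{lm:condition}, w.h.p.\ the process has not stopped early for any other reason.
\end{proof}

We can now bound the discrepancy. The values $x_i$ and $r_i$ do not change after $i$ leaves $A$. If it leaves with $|x_i|\ge1$, then $|\chi_i-x_i|\le\sqrt h\,\Lambda\le\gamma$ and $r_i\ge-\gamma$. Otherwise $r_i\ge c\psi_iq_i-\gamma\ge1\ge|\chi_i-x_i|$. In both cases $|\chi_i-x_i|\le r_i+2\gamma$. Since $M\succ0$ at the end,
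\[
\sum_i\chi_iJP_i\preceq\sum_i(x_iJ+r_iI)P_i+2\gamma I\preceq(u_0+\gamma\tau+2\gamma)I=O(\sqrt\delta)I .
\]

\subsection{Time Complexity}\label{subsc:signtime}
There are $\tau/h=\poly(\log(m)/\delta)$ steps. To prove Theorem~\ref{thm:sign}, it remains to implement one step.

\begin{proof}[Proof of Lemma~\ref{lm:direction}]
Call an operator \emph{fast} if it and its transpose can be applied in time $t\cdot\poly(\Lambda/h)$. Two operations produce fast approximations with operator norm error any fixed power of $h$. First, a fast symmetric matrix with spectrum in $[1/\kappa,\kappa]$, where $\kappa=\poly(\Lambda/h)$, can be inverted by a truncated Neumann series. The approximation is positive semidefinite and at most the true inverse. Second, for a fast symmetric matrix $Y$ of norm $\Lambda^{O(1)}$ and a random sign vector $f$,
\[
\E[f_i(Yf)_i]=Y_{ii},\qquad\E[\diag(Yf)\,Y\diag(f)]=Y\circ Y,
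\]
where $\circ$ is the entrywise product. Except with probability $m\,e^{-\Omega(\Lambda^2)}$, we have $\|Yf\|_\infty\le\Lambda\|Y\|$. So by Theorem~\ref{thm:hoeffding}, an average of $\poly(\Lambda/h)$ samples w.h.p.\ approximates the diagonal of $Y$, and likewise $Y\circ Y$. We nest these operations only a constant number of times. Errors propagate with factors $\Lambda^{O(1)}$, since $\|Y\circ Y'\|\le\|Y\|\|Y'\|$.

As all states so far were valid, $r_i\ge-\gamma$ and $|x_i|\le2$ for all $i$. Hence $I/\Lambda\preceq M\preceq O(1)I$, and we can approximate $X$. For each of the four blocks $X_o$ of $X$, with corresponding matrix $V_l$, let $Y_o=V_l^TX_oV_l$. The numbers $q_i$ and $a_i$ are sums of diagonal entries of the matrices $Y_o$ and $V_l^TX_o^2V_l$. The vector $\varphi$ is the restriction to $A$ of $\sum_o(Y_o\circ Y_o)(\zeta\pm\xi)$, with the signs of $J$. We thus obtain $\tilde q$, $\tilde a$, and a fixed fast matrix $\tilde B$ with $\|\tilde B-B\|\le h$.

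Let $G=\tilde B^T\tilde B/h$. For $S=\diag(s,s)$, define
\[
N_S=(I+S^{1/2}GS^{1/2})^{-1}=S^{-1/2}(S^{-1}+G)^{-1}S^{-1/2}.
\]
Let $\theta_i\le2$ be the sum of the two diagonal entries of $N_S$ that belong to $i$. Start with $s=\mathbf 1$ and perform $O(\log(\Lambda/h))$ rounds, enough to have $2^{\text{rounds}}\ge\|G\|$. In each round, estimate all $\theta_i$ within $0.01$, and halve those $s_i$ whose estimate is at most $0.05$.

One round multiplies $(S^{-1}+G)^{-1}$ by a factor between $\frac12$ and $1$ in the semidefinite order. So $\theta_i$ is multiplied by a factor in $[1,2]$ if $s_i$ is halved, and by a factor in $[\frac12,1]$ if it is not. Consider the final values. If $s_i$ was ever halved, the last such round shows that $\theta_i\le0.12$. If $s_i$ was ever left alone, the last such round shows that $\theta_i\ge0.02$. If $s_i$ was halved in every round, then $\theta_i\ge2/(1+s_i\|G\|)\ge1$. So $\theta_i\ge0.02$ for all $i$. Finally, $G$ has order $2|A|$ and rank at most $|A|$, so $\sum_i\theta_i=\tr N_S\ge|A|$. At least $|A|/3$ indices were therefore never halved, which gives (c).

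Let $0\preceq\tilde N\preceq N_S$ approximate $N_S$ within $h$, and put $y=S^{1/2}\tilde Nf$ for a fresh random sign vector $f$. Then (a) holds since $\tilde N^2\preceq I$. Each diagonal entry of $\tilde N^2$ is at least the square of the corresponding entry of $\tilde N$. So $\E[\xi_i^2+\zeta_i^2]\ge s_i\theta_i^2/2-\err$, which gives (b). We have $\|\tilde BS^{1/2}N_S\|\le\sqrt h$, and hence $\|BS^{1/2}\tilde N\|\le\err$. By Hoeffding's inequality, (d) holds outside a symmetric event of probability $m\,e^{-\Omega(\Lambda^2)}$. Replacing $y$ by $0$ on this event preserves (a), and changes (b) only by $\err$.
\end{proof}

\section{Thin Trees for Sparse Graphs}\label{sc:sparse}
To preserve the packing under halving, we use conductances under which all leverages are close to $1/k$. The existence of such a normalization and its use for this purpose are due to~\cite{Ope26a}, following Barthe~\cite{Bar98}. We compute it by a monotone process similar to proportional allocation~\cite{AZM18}.

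\begin{lemma}\label{lm:conductances}
There exists an algorithm that, given a sparse graph $H$ with $\Phi(H)\ge k\ge1$ and a parameter $\eta$ with $1/\eta=\tO(1)$ and $\eta<1$, w.h.p.\ computes in time $\tO(n)$ positive edge weights of ratio $2^{\tO(1)}$ under which every leverage is at most $(1+\eta)^6/k$.
\end{lemma}
\begin{proof}
Let $\alpha=1+\eta$. Choose an integer $\ell=\tO(1)$ with $knm^2\alpha^{-\ell}\le\eta$, and let $N=1+\ell(1+\lceil\log_\alpha(m)\rceil)$. Start with unit weights and perform $N$ rounds. In each round, estimate all leverages within a factor $\alpha$, and divide by $\alpha$ the weight of every edge whose estimate is at least $\alpha^4/k$.

A round multiplies each resistance by a factor in $[1,\alpha]$. So it multiplies the leverage of a reduced edge by a factor in $[1/\alpha,1]$, and any other leverage by a factor in $[1,\alpha]$. Consequently, an edge that was ever reduced has final leverage at least $\alpha^2/k$, and an edge that was ever left alone has final leverage at most $\alpha^6/k$. It remains to show that no edge is reduced $N$ times.

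Let $S_j$ be the set of edges reduced at least $j\ge1$ times, and let $\cP$ be the partition into components of $H-S_j$. Then $|S_j|\ge k(|\cP|-1)$. Suppose that a spanning tree has at least $|\cP|$ edges in $S_{j+\ell}$. Removing them leaves more than $|\cP|$ components, two of which are joined by an edge outside $S_j$. Exchanging this edge for an edge of $S_{j+\ell}$ multiplies the weight of the tree by at least $\alpha^\ell$. Every tree arises in at most $m^2$ ways, so a random tree is of this kind with probability at most $m^2\alpha^{-\ell}$. Summing leverages over $S_{j+\ell}$ gives
\[
\alpha^2|S_{j+\ell}|/k\le|\cP|-1+nm^2\alpha^{-\ell}\le(|S_j|+\eta)/k .
\]
Hence $|S_j|\ge\alpha|S_{j+\ell}|$. If $S_N$ were nonempty, we would get $|S_1|>m$.
\end{proof}

\begin{theorem}\label{thm:halve}
There exists an algorithm that, given $k\ge k_0$ and a sparse graph $H$ with $\Phi(H)\ge k$, w.h.p.\ computes in time $\tO(n)$ edge-disjoint subgraphs $H^+$ and $H^-$ with
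\[
\Phi(H^\pm)\ge(\tfrac12-\epsilon_k)k,\qquad H^\pm(\partial S)\le(\tfrac12+\epsilon_k)H(\partial S)\quad\text{for all }S\subseteq V,
\]
where $\epsilon_k=Ck^{-1/20}$.
\end{theorem}
\begin{proof}
Compute $H'$ and $D$ by Theorem~\ref{thm:prune}. Apply Lemma~\ref{lm:conductances} to $H'$, and call the resulting weighted graph $\hat H$, with weights $c_e$. Its leverages are at most $(1+O(\eta))/k$. With the maps of Theorem~\ref{thm:laplacian}(b), define for $e\in H'$
\[
v_{1,e}=U_Db_e,\qquad v_{2,e}=\sqrt{c_e}\,U_{\hat H}b_e .
\]
As $D\supseteq H'$, both families satisfy the hypotheses of Theorem~\ref{thm:sign} with $\delta=\Theta(\eta)$ and $t=\tO(n)$. In time $\tO(n)$ we obtain signs such that, for all $x\in\R^V$,
\[
\Big|\sum_e\chi_e(b_e^Tx)^2\Big|\le O(\sqrt\eta)\,x^TL_Dx,\qquad\Big|\sum_e\chi_ec_e(b_e^Tx)^2\Big|\le O(\sqrt\eta)\,x^TL_{\hat H}x .
\]
Let $H^\pm$ consist of the edges of $H'$ with sign $\pm1$. The first inequality with $x=\mathbf 1_S$, together with Theorem~\ref{thm:prune}(ii), gives the bound on cuts.

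By the second inequality, the Laplacian of $H^\pm$ with weights $c$ is at least $(\frac12-O(\sqrt\eta))L_{\hat H}$. So $H^\pm$ is connected, and its leverages under these weights are at most $(2+O(\sqrt\eta))/k$. A spanning tree has at least $|\cP|-1$ edges crossing a partition $\cP$, so the leverages of the crossing edges sum to at least $|\cP|-1$. This gives the bound on $\Phi(H^\pm)$.
\end{proof}

\begin{theorem}\label{thm:sparse}
There exists an algorithm that, given $k\ge\frac12$ and a sparse graph $H$ with $\Phi(H)\ge k$, w.h.p.\ computes in time $\tO(n)$ a family of $\Omega(k)$ edge-disjoint spanning trees of $H$ that are all $O(1/k)$-thin.
\end{theorem}
\begin{proof}
Choose $k_0$ so large that $\epsilon_{k}\le\frac1{10}$ for $k\ge k_0$. Let $\kappa_0=k$ and $\kappa_{i+1}=(\frac12-\epsilon_{\kappa_i})\kappa_i$, and let $I\ge0$ be the first index with $\kappa_I<k_0$. Then $\kappa_I=\Theta(1)$. Apply Theorem~\ref{thm:halve} recursively to both halves, to depth $I$. The $\kappa_i$ decrease geometrically, so $\sum_{i<I}\epsilon_{\kappa_i}=O(1)$. It follows that $2^I=\Theta(k)$ and $\prod_{i<I}(\frac12+\epsilon_{\kappa_i})=O(1/k)$. We thus obtain $\Theta(k)$ edge-disjoint connected spanning subgraphs, each containing an $O(1/k)$ fraction of every cut of $H$. We return one spanning tree of each. There are $O(k)=O(\log(n))$ calls in total.
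\end{proof}

\section{Adaptation to Weighted Graphs}\label{sc:weighted}
We reduce to sparse graphs by sampling and then taking a forest packing. We use the sparse certificates of Nagamochi and Ibaraki~\cite{NI92}. Given a $j$-edge-connected multigraph, represented by $m$ edges with multiplicities, their algorithm finds in time $O(m+n\log(n))$ a $j$-edge-connected subgraph of total multiplicity at most $jn$. Let $K=2\lceil C\log(n)\rceil$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma=\sum_ew(e)\cost(e)$. Delete the edges of cost more than $2\Gamma/\lambda$; their total weight is at most $\lambda/2$. Then reduce every weight above $\lambda/2$ to $\lambda/2$. The resulting weights $w'\le w$ have minimum cut at least $\lambda/2$.

Give each edge $e$ an independent random multiplicity, obtained by rounding $2Kw'(e)/\lambda$ up or down so that its expectation is preserved. Every cut has expected size at least $K$. By Theorem~\ref{thm:chernoff} and cut counting, w.h.p.\ every cut is within a factor $1\pm\frac12$ of its expectation. The expected cost is at most $2K\Gamma/\lambda$, and each copy costs at most $2\Gamma/\lambda$. So w.h.p.\ the total cost is $O(K\Gamma/\lambda)$.

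Let $H$ be a $(K/2)$-edge-connected sparse certificate of this multigraph. It is sparse, and
\[
\Phi(H)\ge K/4,\qquad H(\partial S)\le3Kw(\partial S)/\lambda,\qquad\cost(H)=O(K\Gamma/\lambda).
\]
Theorem~\ref{thm:sparse} gives $\Omega(K)$ disjoint trees that are $O(1/K)$-thin in $H$. The cheapest of them has both required properties. Constructing $H$ takes time $O(m+n\log(n))$, and the rest takes time $\tO(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:packing}]
If $k\le K$, apply Theorem~\ref{thm:sparse} to a $k$-edge-connected sparse certificate. Otherwise, color the edges independently and uniformly with $j=\lfloor k/K\rfloor$ colors. By Theorem~\ref{thm:chernoff} and cut counting, w.h.p.\ every color class contains a $(1\pm\frac12)/j$ fraction of every cut. Apply Theorem~\ref{thm:sparse} to a $(K/2)$-edge-connected sparse certificate of each class. This gives $\Omega(jK)=\Omega(k)$ disjoint trees of thinness $O(1/(jK))=O(1/k)$. The running time is $O(m)+\tO(jn)$, which is $\tO(m)$ because $m\ge kn/2$.
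\end{proof}

\section{Conclusion}
We have shown that spanning trees of optimal thinness can be computed in time $O(m+n\log^{O(1)}(n))$. Thus the logarithmic loss of sampling can be avoided at an additive cost that is near-linear in the number of vertices. The shortcuts needed for this are ordinary graphs that can be routed in the input with constant congestion.

Several questions remain open. Most of the logarithmic factors in our bound come from the signing walk, and it would be interesting to replace it by a combinatorial procedure. Our algorithm uses randomness in the pruning, in the signing, and in the resistance estimates, and we do not know a deterministic near-linear one. Finally, our halving discards edges, so it bounds each cut from above only. One may ask for a near-linear-time algorithm that finds a two-sided cut sparsifier in which all edges have the same weight $\Omega_\epsilon(\lambda)$.

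\appendix
\section{Tail bounds}
We use the following standard inequalities. For the matrix statement, see~\cite{Tro12}.

\begin{theorem}\label{thm:chernoff}
Let $Y$ be a sum of independent random variables with values in $[0,1]$, and let $\mu=\E[Y]$. Then $\Pr[|Y-\mu|>\epsilon\mu]\le2e^{-\epsilon^2\mu/3}$ for $\epsilon\in(0,1]$, and $\Pr[Y\ge s]\le2^{-s}$ for $s\ge6\mu$.
\end{theorem}

\begin{theorem}\label{thm:hoeffding}
A martingale with $N$ increments of absolute value at most $\rho$ ever deviates from its initial value by more than $s$ with probability at most $2e^{-s^2/(2N\rho^2)}$. The average of $N$ independent, identically distributed $d\times d$ matrices of norm at most $\rho$ deviates from its expectation by more than $\epsilon$ in operator norm with probability at most $2d\,e^{-N\epsilon^2/(32\rho^2)}$.
\end{theorem}

\end{document}
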